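\documentclass{amsart}

\usepackage{amssymb, amsthm}

\allowdisplaybreaks[4]

\newcommand{\vn}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}

\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{Bubbling in finite and infinite time for surface diffusion flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct spheres in $\R^3$ whose surface diffusion flow stays embedded and becomes singular in
finite time, although the mean curvature and the total curvature stay bounded.  The singularity is
of type II and is modelled on a catenoid.  This realises the concentration of a finite amount of
curvature allowed by the lifespan theorem of McCoy, Wheeler and Williams, and disproves a recent
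conjecture of Wheeler.  We also construct embedded solutions which exist for all time and converge
to two tangent spheres, with curvature of size $\exp\big((1+o(1))\sqrt{6t}\big)$.
\end{abstract}

\maketitle

\section{Introduction.}

Let $M$ be a closed oriented surface.  A family of immersions $f:M\times[0,T)\rightarrow\R^3$, with
images $M_t$, unit normal $\nu$, second fundamental form $A$ and mean curvature
$H=\operatorname{tr}A$, moves by surface diffusion if
\begin{equation}
\label{SD}
\tag{SD}
\frac{\partial}{\partial t}f = (\Delta H)\nu.
\end{equation}
Here the unit sphere with its outer normal has $H=2$, and $T$ always denotes the maximal time of
smooth existence.  The enclosed volume is constant along \eqref{SD}, while
\[
\frac{d}{dt}\int_M d\mu = -\int_M|\nabla H|^2d\mu.
\]
Our subject is the way in which a solution can degenerate.  The starting point is the following
result of McCoy, Wheeler and Williams \cite[Theorem 2]{MWW}, which we quote for surfaces and without
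a constraint; see also \cite{Wsph}.

\begin{thm}[Lifespan Theorem]
\label{t:lifespan}
There are absolute constants $\epsilon_0>0$ and $c<\infty$ such that if $\rho>0$ and a solution of
\eqref{SD} with smooth initial data satisfies
\[
\int_{f^{-1}(B_\rho(p))}|A|^2d\mu\Big|_{t=0}\le\epsilon_0\qquad\text{for all }p\in\R^3,
\]
then $T\ge\rho^4/c$.
\end{thm}

The models for this theorem are the results of Struwe \cite{St} on harmonic map flow and of Kuwert
and Sch\"atzle \cite{KS1} on Willmore flow.  For those flows the scale invariant energy is bounded a
priori.  At a singularity a finite amount of it collapses to a point, and magnification reveals a
stationary solution, or bubble.  For \eqref{SD} there is no a priori bound on $\int_M|A|^2d\mu$, and
Theorem \ref{t:lifespan} leaves open whether bubbling ever takes place.

The first singularities of closed surfaces under \eqref{SD} were constructed only recently, by
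Wheeler \cite{Wpinch}, and they are of a different nature.  A neck shrinks at the self-similar rate
$(T-t)^{1/4}$ and leaves a double cone, near which the integral of $|A^o|^2$ diverges; here $A^o$ is
the trace-free part of $A$.  In the same paper it is proposed that embeddedness forces this
divergence.

\begin{conj}[Wheeler \cite{Wpinch}]
Suppose that $T<\infty$, that $f(\cdot,t)$ is an embedding for all $t<T$, and that the curvature
blows up at $p\in\R^3$.  Then
\[
\lim_{t\rightarrow T}\int_{f^{-1}(B_\rho(p))}|A^o|^2d\mu=\infty\qquad\text{for every }\rho>0.
\]
\end{conj}

An embedded flow could then be continued under any finite bound on the total curvature.  We prove
that the conjecture is false, and that bubbling does occur.

\begin{thm}[Bubbling in finite time]
\label{t:finite}
For every $\epsilon>0$ there is a smooth embedding $f_0:S^2\rightarrow\R^3$ with
$\int|A^o|^2d\mu<8\pi$ whose flow \eqref{SD} has $T<\infty$ and the following properties.
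\begin{enumerate}
\item[(i)] For every $t<T$ the map $f(\cdot,t)$ is an embedding, and
\[
|H-2|\le\epsilon,\qquad \int|\nabla H|^2d\mu\le\epsilon,\qquad\int|A|^2d\mu\le24\pi+\epsilon.
\]
\item[(ii)] There is a positive function $\lambda$, with $\lambda(t)\rightarrow0$ as $t\rightarrow
T$, such that $\lambda(t)^{-1}M_t$ converges smoothly on compact sets to the catenoid of waist
radius one, and $\lambda(t)\max_{M_t}|A|\rightarrow\sqrt2$.
\item[(iii)] On compact subsets of $\R^3\setminus\{0\}$ the surfaces $M_t$ converge smoothly to the
union $M_T$ of two convex $C^{1,1}$ spheres which touch at the origin.  As measures on $\R^3$,
\[
|A|^2d\mu_t\rightharpoonup|A|^2d\mu_T+8\pi\delta_0.
\]
\end{enumerate}
Moreover $\lambda(t)=o\big(\sqrt{T-t}\big)$.  In particular the singularity is of type II, meaning
that $(T-t)^{1/4}\max_{M_t}|A|$ is unbounded.
\end{thm}

The same bubble can also take infinitely long to form, and in this case we determine the rate.

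\begin{thm}[Bubbling in infinite time]
\label{t:infinite}
For every $\epsilon>0$ there is a smooth embedding $f_0:S^2\rightarrow\R^3$ with
$\int|A^o|^2d\mu<8\pi$ whose flow \eqref{SD} has $T=\infty$ and properties {\rm(i)--(iii)}.  The
limit consists of the unit spheres centred at $(0,0,\pm1)$, and
\[
\lim_{t\rightarrow\infty}\frac{\log\max_{M_t}|A|}{\sqrt t}=\sqrt6.
\]
\end{thm}

By restarting the flow of Theorem \ref{t:finite} close to time $T$, one sees that Theorem
\ref{t:lifespan} fails for every $\epsilon_0>8\pi$, even among flows which remain embedded.  Adding
a bound on $H$ does not repair it.  This separates \eqref{SD} from mean curvature flow of closed
embedded surfaces in $\R^3$, where $H$ blows up at the first singular time by the theorem of Li and
Wang \cite{LW}; Stolarski's singular mean curvature flows with bounded $H$ \cite{Sto} are of high
dimension.

Theorem \ref{t:infinite} shows that global existence and embeddedness do not imply convergence to a
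round sphere.  For closed plane curves, by contrast, global existence implies smooth convergence
\cite{Wcurve}.  Surfaces with sufficiently small $\int|A^o|^2d\mu$ do converge to a sphere
\cite{Wsph}, and for Willmore flow of spheres the bound $8\pi$ is sufficient \cite{KS2}.  Each of
our theorems shows that this bound is insufficient for \eqref{SD}.

The flow goes back to Mullins \cite{Mu}, and its local theory for immersed hypersurfaces is due to
Escher, Mayer and Simonett \cite{EMS}.  The conical pinchoff established in \cite{Wpinch} had been
predicted by Wong, Miksis, Voorhees and Davis \cite{WMVD} and by Bernoff, Bertozzi and Witelski
\cite{BBW}.  Two other known phenomena lie behind our examples.  One is the instability of unduloids
\cite{BBW,LS}.  The other is that separate sheets can collide, as shown by Giga and Ito \cite{GI}
and Mayer and Simonett \cite{MS}.  Theorem \ref{t:finite} is the counterpart for \eqref{SD} of the
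example of Chang, Ding and Ye \cite{CDY} for harmonic map flow.

Our surfaces consist of two almost round lobes joined by a catenoidal neck of radius $\lambda$.  Such
a neck spans a gap of about $2\lambda\log(1/\lambda)$.  Within our symmetry class it has one unstable
mode, which we suppress by a connectedness argument of Wa\.zewski type; Chen and Sun \cite{CS} use a
related selection of a critical neck for mean curvature flow.  The size of the neck then follows the
gap.  If the lobes are initially a little flattened, they collide as they become round, and the neck
closes in finite time.  If they are initially round, they are drawn together only by the neck, and
never meet.

All estimates are made on the flux $\nabla H$, so that no approximate solution has to be
constructed.  The main one is a bound for $\int|\nabla H|^2d\mu$ which is independent of $\lambda$.
In two dimensions this just fails to bound $H$, and we need the sign of $H$ to prove embeddedness.  A
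hole-filling argument in the time variable supplies the missing decay.

Section 2 fixes coordinates and constructs the unstable mode of the catenoid.  In Section 3 we
describe surfaces with a small neck and small flux, and in Section 4 we derive differential
inequalities for them.  Section 5 selects the solutions we want and decides whether their lifespan is
finite.  The pointwise bound for $H$ is obtained in Section 6.  Theorems \ref{t:finite} and
\ref{t:infinite} are proved in Section 7, and Section 8 has some further comments.

\section{Notation and preliminary results.}

A smooth closed immersion has a unique maximal flow \eqref{SD}, which on compact time intervals
depends continuously on the initial immersion in the smooth topology; see \cite{EMS}.  In
particular, symmetries persist.  We use the following local estimates, taken from
\cite[Theorem 20]{Wsph} and from \cite[Proposition 22]{MWW} and its proof.

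\begin{thm}[Local estimates]
\label{t:local}
There are absolute constants $\epsilon_1,c_1>0$ with the following property.  Suppose that $f$ is a
smooth solution of \eqref{SD} on $[0,t_1]$, where $t_1\le c_1\rho^4$, and that
$\int_{f^{-1}(B_\rho(p))}|A|^2d\mu\le\epsilon_1$ on this interval.  Then on $f^{-1}(B_{\rho/2}(p))$
we have $|\nabla_{(k)}A|\le C(k)t^{-(k+1)/4}$.  On the same set $|\nabla_{(k)}A|$ is also bounded in
terms of $k$, $\rho$ and the initial $L^2$ norms of $A,\ldots,\nabla_{(k+2)}A$ over
$f^{-1}(B_\rho(p))$.
\end{thm}

To verify smallness hypotheses we use Simon's area bound for closed surfaces \cite{Si},
\begin{equation}
\label{e:simon}
\mu\big(f^{-1}(B_\rho(p))\big)\le C\rho^2\int_MH^2d\mu.
\end{equation}

By a \emph{dumbbell} we mean a smooth immersed sphere of revolution about the $z$-axis whose two
halves are exchanged by the reflection $z\mapsto-z$.  The upper half is generated by a curve
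$(r(s),z(s))$ parametrised by arc length.  This curve leaves the waist $(\lambda,0)$ with $z_s=1$,
and has $r>0$ until it ends at the pole.  The normal is $\nu=(z_s,-r_s)$ and the principal curvatures
are $k_1=r_sz_{ss}-z_sr_{ss}$ and $k_2=z_s/r$.

We work with the area coordinate
\[
x=\int_0^sr\,ds\in[0,X],
\]
and put $u=r^2$.  From now on a prime denotes $\partial_x$, and integrals in $x$ without limits are
over $[0,X]$.  For a function $\phi$ with the symmetries of the dumbbell,
\[
\int_M\phi\,d\mu=4\pi\int\phi\,dx,\qquad|\nabla\phi|^2=u\phi'^2,\qquad\Delta\phi=(u\phi')'.
\]
Define
\[
J=uH',\qquad V=J'=\Delta H,\qquad P=\tfrac12u(k_2-k_1)=rz_s-\tfrac12uH.
\]
Thus $J$ is the flux and $V$ is the speed.  The quantity $P$ is the force, which is constant on a
Delaunay surface; compare \cite{KKS}.  From $u'=2r_s$, $u''=-2k_1k_2$ and $(rz_s)_s=rr_sH$ we obtain
\begin{equation}
\label{e:structure}
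z'=k_2=\frac H2+\frac Pu,\quad P'=-\frac J2,\quad
u''=\frac{2P^2}{u^2}-\frac{H^2}2,\quad|A|^2=\frac{2P^2}{u^2}+\frac{H^2}2.
\end{equation}
The functions $J$ and $uV'$ vanish at both ends of $[0,X]$, and
\[
u(0)=\lambda^2,\quad u'(0)=0,\quad P(0)=\lambda-\tfrac12\lambda^2H(0),\quad
u(X)=P(X)=0,\quad u'(X)=-2.
\]
Let $L=\Delta+|A|^2$ be the Jacobi operator.  We will use the form and the norms
\begin{gather*}
Q(\phi,\chi)=\int\big(u\phi'\chi'-|A|^2\phi\chi\big)dx,\\
\vn{\Phi}_0^2=\int\frac{\Phi^2}u\,dx,\qquad
\vn{\phi}_1^2=\int\big(u\phi'^2+\phi^2\big)dx+\phi(0)^2,
\end{gather*}
and the abbreviations
\[
D=\vn{J}_0^2=\frac1{4\pi}\int_M|\nabla H|^2d\mu,\qquad N=\vn{V}_1^2,\qquad
\Lambda=\log\frac1\lambda,\qquad\ell=1+|\log u|.
\]
The letters $c$ and $C$ stand for positive absolute constants.

On the upper half of the catenoid $r=\sqrt{1+s^2}$ we write $y\in[0,\infty)$ for the area coordinate
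and $U(y)$ for $r^2$.  Then
\[
U_{yy}=\frac2{U^2},\quad U(0)=1,\quad U_y(0)=0,\quad U_y^2=4-\frac4U,\quad
\frac14\le\frac U{2+2y}\le1,
\]
and $U/(2+2y)\rightarrow1$ as $y\rightarrow\infty$.  Let $\cH$ be the Hilbert space of functions on
$[0,\infty)$ with norm $\vn{\phi}_\cH^2=\int_0^\infty U\phi_y^2\,dy+\phi(0)^2$, and let
\[
Q_0(\phi,\chi)=\int_0^\infty\big(U\phi_y\chi_y-2U^{-2}\phi\chi\big)dy.
\]

\begin{lem}[The unstable mode]
\label{l:mode}
There are a constant $\kappa>0$ and a smooth function $\psi$ on $[0,\infty)$, with $\psi_y(0)=0$ and
$W:=(U\psi_y)_y\not\equiv0$, such that $\psi$ and its derivatives decay faster than every power of
$y$, and for all $\phi\in\cH$
\begin{equation}
\label{e:mode}
Q_0(\phi,W)=\kappa\int_0^\infty\phi\psi\,dy,\qquad
Q_0(\phi,\phi)\ge c\vn{\phi}_\cH^2-C\Big(\int_0^\infty\phi\psi\,dy\Big)^2.
\end{equation}
\end{lem}

\begin{proof}
All integrals in this proof are over $[0,\infty)$ unless indicated.  Since
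$\phi^2\le C\log(e+y)\vn{\phi}_\cH^2$, the functional $\int U^{-2}\phi^2dy$ is weakly continuous on
$\cH$, and $\vn{\phi}_\cH^2$ is equivalent to $\int(U\phi_y^2+U^{-2}\phi^2)dy$.  Let $-\kappa$ be
the infimum of $Q_0(\Phi_y,\Phi_y)$ among functions with
\[
\Phi(0)=0,\qquad\Phi_y\in\cH,\qquad\int U^{-1}\Phi^2dy\le1.
\]
Using the logarithmic bound for large $y$, and interpolation on a bounded interval, we have
$\vn{\Phi_y}_\cH^2\le CQ_0(\Phi_y,\Phi_y)+C\int U^{-1}\Phi^2dy$.  The infimum is therefore finite
and attained.

To see that it is negative, take $\Phi=y\,\eta(\log y/\log Y)$, where $\eta$ is smooth, equal to $1$
on $(-\infty,1]$ and to $0$ on $[2,\infty)$.  As $Y\rightarrow\infty$ we have
$\int U\Phi_{yy}^2dy=O(1/\log Y)$, while $\int U^{-2}\Phi_y^2dy\rightarrow1$.  Normalising gives
$\kappa>0$.

Let $\Phi$ be a minimiser and $W=\Phi_y$.  With $L_0W=(UW_y)_y+2U^{-2}W$, the Euler--Lagrange
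equation and the natural boundary condition are $(L_0W)_y=-\kappa\Phi/U$ and $W_y(0)=0$.  Put
$\psi=-L_0W/\kappa$.  Then $U\psi_y=\Phi$, so $\psi_y(0)=0$ and $(U\psi_y)_y=W$.  In terms of arc
length,
\[
\psi_{ss}+\frac{r_s}r\psi_s=W,\qquad W_{ss}+\frac{r_s}rW_s+\frac2{r^4}W=-\kappa\psi.
\]
As $s\rightarrow\infty$ this system tends to $\psi_{ssss}=-\kappa\psi$, which has no purely
imaginary characteristic root.  It thus has an exponential dichotomy \cite{Co}: the vector
$(\psi,\psi_s,W,W_s)$ either grows or decays exponentially.  Growth is excluded because $\psi_s$ and
$W_s$ lie in $L^2(r\,ds)$.  Since $s\sim\sqrt{2y}$, the decay statement follows, and integration by
parts gives the identity in \eqref{e:mode}.

Finally, the substitution $\xi=U_y/2$, which is the Gauss map, gives
\[
Q_0(\phi,\phi)=\int_0^1\big((1-\xi^2)\phi_\xi^2-2\phi^2\big)d\xi.
\]
The even Legendre polynomials have eigenvalues $0,6,20,\ldots$.  Hence, in an equivalent Hilbert
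norm, $Q_0(\phi,\phi)=|\phi_+|^2-|\phi_-|^2$, where $\phi_-$ is the component along the constants.
As $Q_0(W,W)<0$, we have $\theta=|W_+|/|W_-|<1$.  If $Q_0(\phi,W)=0$ then
$|\phi_-|\le\theta|\phi_+|$, so $Q_0$ is coercive on this hyperplane.  Subtracting a multiple of $W$
from a general $\phi$ gives the inequality in \eqref{e:mode}.
\end{proof}

\section{A priori estimates for dumbbells with a small neck.}

Put $\omega(x)=(\lambda^2+x)(X-x)$.  Let $\cN_\delta$ be the set of dumbbells whose upper half
encloses the signed volume $\pi\int uz'dx=4\pi/3$ and which satisfy
\begin{equation}
\label{N}
\tag{N}
\lambda<\delta,\qquad D<\delta^2,\qquad1<X<3,\qquad\frac18<\frac u\omega<2\quad\text{on }[0,X].
\end{equation}
At $x=X$ the quotient is understood as a limit.  These conditions are open in the smooth topology.
We always take $\delta$ small, and our constants do not depend on it.  In this section and the next,
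$o(1)$ is a quantity which tends to zero with $\delta$, uniformly on $\cN_\delta$.

We call $\{x\le\lambda\}$ the \emph{neck} and $\{x\ge\lambda\}$ the \emph{lobe}, and we write
$y=x/\lambda^2$ and $\tilde u(y)=u/\lambda^2$.  The barycentre of the upper half is at height
$1+\zeta$, where
\[
\zeta=\frac34\int zuz'dx-1.
\]

\begin{lem}
\label{l:shape}
Every dumbbell in $\cN_\delta$ satisfies
\begin{gather}
\label{e:basic}
\lambda+|X-2|\le C\sqrt D,\qquad|H-2|\le C\sqrt{D\ell},\qquad
|P(0)-\lambda|\le C\lambda^2\sqrt\Lambda,\\
\label{e:P}
-C\sqrt D\le\frac Pu\le C\sqrt D+\frac{C\lambda}{\lambda^2+x},\\
\label{e:height}
|z-x|\le C\big(\sqrt D+\lambda\Lambda\big),\qquad|\zeta-\lambda\Lambda|\le C\sqrt D.
\end{gather}
On the lobe
\begin{equation}
\label{e:lobe}
\Big|\frac u{x(X-x)}-1\Big|\le C\big(\sqrt D+\lambda\Lambda\big),\qquad
\big||A|^2-2\big|\le C\Big(\sqrt D\,\ell+\frac{\lambda^2}{x^2}\Big),
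\end{equation}
and on the neck
\begin{equation}
\label{e:neck}
\Big|\frac{\tilde u}U-1\Big|+|\tilde u_y-U_y|
+(1+y)\Big(|\tilde u_{yy}-U_{yy}|+\Big|\lambda^2|A|^2-\frac2{U^2}\Big|\Big)\le C\lambda\Lambda^2.
\end{equation}
In particular $X=2+o(1)$ and $u/\omega=U(y)/(2+2y)+o(1)$, so the last two conditions in \eqref{N}
hold with a fixed margin.
\end{lem}

\begin{proof}
Let $h=H(X/2)$.  We integrate $H'=J/u$ and $P'=-J/2$, using the Cauchy--Schwarz inequality and the
comparability of $u$ and $\omega$.  This gives $|H-h|\le C\sqrt{D\ell}$ and
\begin{equation}
\label{e:P2}
|P-P(0)|\le C\sqrt D\,u\ \text{ on }[0,X/2],\qquad|P|\le C\sqrt D\,u\ \text{ on }[X/2,X].
\end{equation}
Thus $|P|\le C\sqrt D$ everywhere.  Since $|k_2|\le u^{-1/2}$, it follows that $|h|\le C$ and
$|H(0)|\le C\sqrt\Lambda$.  This proves the estimate for $P(0)$, and with it
$\lambda\le2P(0)\le C\sqrt D$ and \eqref{e:P}.

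Integrating the equation for $u''$ from the pole, we find
\begin{equation}
\label{e:uprime}
u'=-2+\frac{h^2}2(X-x)+O\Big(\sqrt D+\frac{\lambda^2}{\lambda^2+x}\Big).
\end{equation}
A second integration and $u(0)=\lambda^2$ give $h^2X=8+O(\sqrt D)$ and $u=2x(X-x)/X+O(\sqrt D)$.
Since $uz'=\frac12uH+P$, the volume condition becomes $hX^2=8+O(\sqrt D)$.  Hence both $h$ and $X$
equal $2+O(\sqrt D)$, which completes \eqref{e:basic}.  Integrating \eqref{e:uprime} from the nearer
endpoint now gives the first part of \eqref{e:lobe}.  The second part follows from
\eqref{e:structure}, \eqref{e:basic} and \eqref{e:P}.

On $[0,X/2]$, equation \eqref{e:uprime} also gives
\[
|u-2(\lambda^2+x)|\le C\big(\lambda^2\log(e+y)+\sqrt D\,x+x^2\big).
\]
Together with \eqref{e:P2} this shows that
\[
\int\Big|\frac Pu-\frac\lambda{2(\lambda^2+x)}\Big|dx
\le C\big(\sqrt D+\lambda+\lambda\Lambda\sqrt D+\lambda^2\Lambda^{3/2}\big)\le C\sqrt D,
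\]
and therefore $z=x+\lambda\Lambda+\frac\lambda2\log(\lambda^2+x)+O(\sqrt D)$.  The weight
$\frac34uz'$ has integral one and equals $\frac34x(2-x)+O(\sqrt D)$, so \eqref{e:height} follows.

On the neck we have $y\le1/\lambda$.  There $|P|\le C\lambda$ and
$|P/\lambda-1|\le C\lambda\sqrt\Lambda(1+y)$ by \eqref{e:P2}, and
$\lambda^2H^2\le C\lambda\Lambda/(1+y)$.  Since
\[
\tilde u_{yy}=\frac{2(P/\lambda)^2}{\tilde u^2}-\frac{\lambda^2H^2}2,
\]
the difference $g=\tilde u-U$ satisfies $g(0)=g_y(0)=0$ and
\[
|g_{yy}|\le\frac{C|g|}{(1+y)^3}+\frac{C\lambda\Lambda}{1+y}.
\]
As $|g(y)|\le y\sup_{[0,y]}|g_y|$ and $(1+y)^{-2}$ is integrable, Gronwall's inequality gives
$|g_y|\le C\lambda\Lambda^2$.  This implies \eqref{e:neck}, where for the last term we use
$\lambda^2|A|^2=\tilde u_{yy}+\lambda^2H^2$.
\end{proof}

\begin{lem}
\label{l:hardy}
On a dumbbell in $\cN_\delta$, let $\phi,\chi,\Phi$ be smooth functions of $x$ with
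$\Phi(0)=\Phi(X)=0$.  Then
\[
|\phi|\le C\sqrt\ell\,\vn{\phi}_1,\qquad|\Phi|\le Cu\sqrt\ell\,\vn{\Phi'}_1,\qquad
|Q(\phi,\chi)|\le C\vn{\phi}_1\vn{\chi}_1.
\]
In particular $\vn{\Phi}_0\le C\vn{\Phi'}_1$ and $D\le CN$.
\end{lem}

\begin{proof}
We have $|\phi(x)-\phi(x_0)|^2\le\vn{\phi}_1^2\,|\int_{x_0}^xu^{-1}dx|$.  A suitable choice of $x_0$
in the middle third of $[0,X]$ gives the first estimate.  The second follows, because the integral of
$\ell^k$ from $x$ to the nearer endpoint is at most $C(k)u\ell^k$.  The choice $x_0=0$ gives
$\phi^2\le C\log(e+y)\vn{\phi}_1^2$ on $[0,X/2]$.  Since
$|A|^2\le C\ell+C\lambda^2(\lambda^2+x)^{-2}$, we conclude that
$\int|A|^2\phi^2dx\le C\vn{\phi}_1^2$.
\end{proof}

We measure the unstable component of the speed by
\[
b=\int V\psi_\lambda\,dx,\qquad a=\lambda^{-2}b,\qquad\text{where }\psi_\lambda(x)=\psi(x/\lambda^2).
\]
Let $V_{\rm in}(y)=V(\min\{\lambda^2y,\lambda\})$.  Then $\vn{V_{\rm in}}_\cH^2\le CN$, and the decay
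of $\psi$ gives
\begin{equation}
\label{e:ab}
a=\int_0^\infty V_{\rm in}\psi\,dy+O\big(\lambda\sqrt N\big),\qquad|a|\le C\sqrt N,\qquad
|b|\le C\sqrt D.
\end{equation}
For the last estimate we used $b=-\int J\psi_\lambda'dx$.

\begin{prop}
\label{p:coercive}
There are absolute constants $c_0,C_0>0$ such that on $\cN_\delta$
\[
Q(V,V)\ge c_0N-C_0\big(a^2+\lambda^2\big).
\]
\end{prop}

\begin{proof}
We split the integral at $x=\lambda$.  On the neck $V^2\le C\Lambda N$.  By \eqref{e:neck} the
contribution of the neck is therefore $Q_0(V_{\rm in},V_{\rm in})+O(\lambda\Lambda^4N)$.  By
\eqref{e:mode} and \eqref{e:ab} this is at least
\[
c\Big(\int_0^\lambda uV'^2dx+V(0)^2\Big)-Ca^2-o(1)N.
\]
Put $\chi(x)=V(\max\{x,\lambda\})$, so that $\int(V-\chi)^2dx=o(1)N$.  By \eqref{e:lobe} and Lemma
\ref{l:hardy} the contribution of the lobe is
\[
\int\big(x(X-x)\chi'^2-2\chi^2\big)dx+o(1)N.
\]
The Legendre operator $-\partial_x\big(x(X-x)\partial_x\big)$ has eigenvalues $0,2,6,\ldots$, and
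its first two eigenfunctions span the affine functions.  The last integral is thus at least
\[
c\int\big(x(X-x)\chi'^2+\chi^2\big)dx-C\Big(\int\chi\,dx\Big)^2-C\Big(\int x\chi\,dx\Big)^2.
\]
The two moments of $\chi$ differ by $o(1)\sqrt N$ from those of $V$, which are
\[
\int V\,dx=0,\qquad\int xV\,dx=-\int J\,dx=-2P(0)=O(\lambda).
\]
Adding the two contributions finishes the proof.
\end{proof}

\section{Evolution equations for integrals of the flux.}

Throughout this section $f$ is a solution of \eqref{SD} which lies in $\cN_\delta$ on some time
interval.  The derivative $\partial_t$ is taken at a fixed point of $S^2$.  The standard formulae
$\partial_tr=k_2Vr$, $\partial_t\,ds=k_1V\,ds$ and $\partial_tH=-LV$, together with $J=rH_s$ and
$dx/u=ds/r$, give
\begin{equation}
\label{e:evol}
\partial_tJ=-u(LV)'+\frac{2PV}uJ,\qquad\partial_t\frac{dx}u=-\frac{2PV}u\,\frac{dx}u.
\end{equation}
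We also have
\[
\partial_tx=v:=\int_0^xHV\,dx,\qquad\dot X=-D,\qquad\dot\lambda=V(0),
\]
and in particular $|\dot\lambda|\le\sqrt N$.  The volume of the upper half is conserved, because
$\int V\,dx=0$.

\begin{lem}
\label{l:zeta}
We have $|\dot\zeta+3\lambda|\le C(D+\lambda^2\Lambda)$.
\end{lem}

\begin{proof}
The first moment $\pi\int zuz'dx$ has time derivative $2\pi\int zV\,dx$.  Hence
\[
\dot\zeta=-\frac32\int Jz'dx=-3P(0)-\frac32\int J(z'-1)\,dx.
\]
By \eqref{e:basic} and \eqref{e:P} we have $\int u(z'-1)^2dx\le C(D+\lambda^2\Lambda)$, and the
claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}
\label{l:b}
We have $|\lambda^2\dot b-\kappa a|\le C\lambda\Lambda^2\sqrt N$.  Consequently
\begin{equation}
\label{e:b2}
\frac d{dt}b^2\ge\kappa a^2-o(1)N,\qquad
\frac d{dt}\frac{b^2}\lambda\ge\frac{\kappa a^2}\lambda-o(1)N.
\end{equation}
\end{lem}

\begin{proof}
Write $b=-\int J\,d\psi_\lambda$, and note that $\partial_t\psi_\lambda=v_1\psi_\lambda'$ with
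$v_1=v-2x\dot\lambda/\lambda$.  By \eqref{e:evol},
\[
\dot b=\int u(LV)'\psi_\lambda'\,dx-\int\frac{2PV}uJ\psi_\lambda'\,dx-\int J(v_1\psi_\lambda')'dx.
\]
Lemmas \ref{l:shape} and \ref{l:hardy} give
\[
\Big|\frac{PV}u\Big|+|v_1'|+\frac{|v_1|}x\le\frac{C\ell}\lambda\sqrt N.
\]
The last two integrals are therefore bounded by
\[
\frac C\lambda\sqrt{ND}\Big(\int u\ell^2\big(\psi_\lambda'^2+x^2\psi_\lambda''^2\big)dx\Big)^{1/2}
\le\frac{C\Lambda}\lambda\sqrt N.
\]
Since $u\psi_\lambda'$ and $uV'$ vanish at both ends, the first integral equals
$Q(V,\Delta\psi_\lambda)=\lambda^{-2}Q(V,\tilde W)$, where $\tilde W=(\tilde u\psi_y)_y$.  In the
variable $y$,
\[
Q(V,\tilde W)=\int_0^{X/\lambda^2}\big(\tilde uV_y\tilde W_y-\lambda^2|A|^2V\tilde W\big)dy.
\]
On the lobe $u$, $|u'|$, $|u''|$ and $|A|^2$ are at most $C\ell$, so by the decay of $\psi$ the lobe
contributes $O(\lambda\sqrt N)$.  On the neck, \eqref{e:neck} shows that $\tilde u\tilde W_y-UW_y$
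and $\lambda^2|A|^2\tilde W-2U^{-2}W$ are bounded by $C\lambda\Lambda^2(1+y)^{-2}$.  With
\eqref{e:mode} and \eqref{e:ab} we obtain
\[
Q(V,\tilde W)=Q_0(V_{\rm in},W)+O\big(\lambda\Lambda^2\sqrt N\big)
=\kappa a+O\big(\lambda\Lambda^2\sqrt N\big).
\]
This proves the first assertion.  It implies
$\frac d{dt}b^2=2a\lambda^2\dot b\ge\kappa a^2-C\lambda^2\Lambda^4N$.  Both parts of \eqref{e:b2}
follow, since $|\dot\lambda|b^2/\lambda^2=|\dot\lambda ab|\le C\sqrt D\,N$.
\end{proof}

The next estimate is the central one.  Section 5 needs only the case $\Phi=0$; the general case is
used in Section 6.  Put $K=2C_0/\kappa$.

\begin{prop}
\label{p:energy}
Let $\Phi=\hat\Phi(x/X)$, where $\hat\Phi$ is a smooth function on $[0,1]$ which is independent of
time and vanishes at $0$ and $1$.  Then
\begin{equation}
\label{e:energy}
\frac d{dt}\Big(\vn{J-\Phi}_0^2-Kb^2\Big)
\le-c_0N+C\lambda^2+C\big(1+\vn{\Phi}_0^2\big)\vn{\Phi'}_1^2.
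\end{equation}
Moreover,
\begin{equation}
\label{e:cone}
\frac d{dt}\Big(D-\frac{b^2}\lambda\Big)<0\qquad\text{whenever }b^2\ge\lambda D.
\end{equation}
\end{prop}

\begin{proof}
We have $\partial_t\Phi=v_2\Phi'$ with $v_2=v+xD/X$.  From \eqref{e:evol} and two integrations by
parts,
\[
\frac d{dt}\vn{J-\Phi}_0^2=-2Q(V,V-\Phi')+2\int\frac{PV}{u^2}\big(J^2-\Phi^2\big)dx
-2\int\frac{(J-\Phi)\Phi'v_2}u\,dx.
\]
By \eqref{e:P} we have $\int P^2\ell^2u^{-1}dx\le C(D+\lambda^2\Lambda^3)\le C$.  Lemma
\ref{l:hardy} therefore gives, for $\Psi=J$ and for $\Psi=\Phi$,
\[
\int\frac{|PV|}{u^2}\Psi^2dx\le C\sqrt N\,\vn{\Psi'}_1\int\frac{|P\Psi|\ell}u\,dx
\le C\sqrt N\,\vn{\Psi'}_1\vn{\Psi}_0.
\]
The function $v_2$ vanishes at both ends and $|v_2'|\le C\ell\sqrt N$, so $|v_2|\le Cu\ell\sqrt N$.
The last integral in the identity is thus bounded by $C\sqrt N\vn{\Phi'}_1\vn{J-\Phi}_0$.  With
Proposition \ref{p:coercive} and the boundedness of $Q$ we arrive at
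\[
\frac d{dt}\vn{J-\Phi}_0^2\le-\big(2c_0-C\sqrt D\big)N+2C_0\big(a^2+\lambda^2\big)
+C\sqrt N\big(1+\vn{\Phi}_0\big)\vn{\Phi'}_1.
\]
The first part of \eqref{e:b2} and Young's inequality give \eqref{e:energy}.  The second part of
\eqref{e:b2}, with $\Phi=0$, gives
\[
\frac d{dt}\Big(D-\frac{b^2}\lambda\Big)\le2C_0\lambda^2-\frac{\kappa a^2}{2\lambda}.
\]
If $b^2\ge\lambda D$ then $a^2/\lambda\ge D/\lambda^4\ge c/\lambda^2$ by \eqref{e:basic}, and
\eqref{e:cone} follows.
\end{proof}

\section{Balanced flows and their lifespan.}

We now fix $\delta$ small enough for the preceding results and for the absorptions in the proof of
Proposition \ref{p:trap} below.  For a flow starting in $\cN_\delta$, let $[0,T_\delta)\subset[0,T)$
be the maximal interval on which it stays there.  We call the flow \emph{balanced} if
\begin{equation}
\label{B}
\tag{B}
b^2\le\lambda D\qquad\text{on }[0,T_\delta).
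\end{equation}

\begin{prop}
\label{p:select}
Let $f_0^\sigma$, $\sigma\in[-1,1]$, be a continuous path in $\cN_\delta$ such that
$\pm b>\sqrt{\lambda D}$ at $\sigma=\pm1$.  Then for some $\sigma$ the flow starting from
$f_0^\sigma$ is balanced.
\end{prop}

\begin{proof}
Let $I_\pm$ be the set of $\sigma$ for which $\pm b>\sqrt{\lambda D}$ at some time in
$[0,T_\delta)$.  Both sets are nonempty, and they are open by continuous dependence.  By
\eqref{e:cone}, once the inequality $b^2>\lambda D$ holds it persists until $T_\delta$, and $b$ then
keeps its sign.  So $I_+$ and $I_-$ are disjoint, and they cannot cover $[-1,1]$.
\end{proof}

Along a balanced flow the function $F=D-Kb^2$ satisfies $D/2\le F\le D$.  By \eqref{e:energy} and
$D\le CN$,
\begin{equation}
\label{e:F}
\dot F\le-c_0N+C\lambda^2\le-cF+C\lambda^2.
\end{equation}

\begin{prop}
\label{p:trap}
There are absolute constants $\delta_1\in(0,\delta)$ and $C_1$ such that every balanced flow
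starting in $\cN_{\delta_1}$ has $T_\delta=T$ and the following properties.  Here $E$ is the initial
value of $\lambda\Lambda+\sqrt D$.
\begin{enumerate}
\item[(a)] On $[0,T)$ we have $\lambda\Lambda+\sqrt D\le CE$, and
$\int_0^T(\lambda+N)\,dt\le CE\le1$.
\item[(b)] If $T<\infty$, then $\lambda(t)=o(\sqrt{T-t})$ as $t\rightarrow T$.  If $T=\infty$, then
$\lambda$ and $D$ tend to zero.
\item[(c)] If $\zeta(0)+C_1D(0)<0$, then $T<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{l:zeta} and \eqref{e:F} we can choose $C_1$ so that
$\frac d{dt}(\zeta+C_1F)\le-\lambda-N$.  Thus for $t<T_\delta$
\begin{equation}
\label{e:lyap}
\zeta(t)+\int_0^t(\lambda+N)\,d\tau\le\zeta(0)+C_1D(0)\le CE.
\end{equation}
Inequality \eqref{e:F} also gives $D(t)\le2D(0)+C\sup_{[0,t]}\lambda^2$.  By \eqref{e:height},
\[
\sup_{[0,t]}\lambda\Lambda\le CE+C\sup_{[0,t]}\lambda,
\]
and the last term can be absorbed because $\Lambda\ge\log(1/\delta)$.  Hence
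$\lambda\Lambda+\sqrt D\le CE$.  The integral bound then follows from \eqref{e:lyap} and
$\zeta\ge-C\sqrt D$.  If $\delta_1$ is small, these estimates and Lemma \ref{l:shape} show that all
the conditions \eqref{N} hold with a fixed margin.  So $T_\delta=T$, and (a) is proved.

Suppose $T<\infty$.  Since $\dot\lambda^2\le N$, the waist radius has a limit at $T$.  If this limit
were positive, then $|A|^2\le C(\ell+\lambda^{-2})$ would bound $\int_M|A|^4d\mu$ on $[0,T)$.  By
\eqref{e:simon} and the Cauchy--Schwarz inequality, the hypothesis of Theorem \ref{t:lifespan} would
then hold at every time with one fixed $\rho>0$, contradicting $T<\infty$.  The limit is therefore
zero, and
\[
\lambda(t)^2\le(T-t)\int_t^TN\,d\tau=o(T-t).
\]

Suppose $T=\infty$.  Then $\lambda$ is integrable and uniformly continuous, so $\lambda\rightarrow0$.
By \eqref{e:F} we have $D\rightarrow0$, and by \eqref{e:height} also $\zeta\rightarrow0$.  Letting
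$t\rightarrow\infty$ in \eqref{e:lyap} gives $\zeta(0)+C_1D(0)\ge0$.  This proves (b) and (c).
\end{proof}

\begin{prop}
\label{p:immortal}
For every $B>0$ there is a $\delta_2\in(0,\delta_1)$ with the following property.  A balanced flow
starting in $\cN_{\delta_2}$ with $\sqrt{D(0)}\le B\lambda(0)$ has $T=\infty$, and
$\Lambda(t)^2/t\rightarrow6$ as $t\rightarrow\infty$.
\end{prop}

\begin{proof}
Let $B_1>B$, and let $[0,t_1)$ be the maximal interval on which $\sqrt D<B_1\lambda$.  In this proof
$o(1)$ tends to zero with $\lambda$, at a rate depending on $B_1$.  By Proposition \ref{p:trap}(a) it
is as small as we wish at all times, provided $\delta_2$ is small.  On $[0,t_1)$, estimate
\eqref{e:height} and Lemma \ref{l:zeta} give
\begin{equation}
\label{e:slow}
\zeta=(1+o(1))\lambda\Lambda,\qquad\dot\zeta=-(3+o(1))\lambda.
\end{equation}
Hence $\hat\lambda=\zeta/|\log\zeta|$ satisfies $\hat\lambda=(1+o(1))\lambda$ and
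$\frac d{dt}\log\hat\lambda=o(1)$.  By \eqref{e:F},
\[
\frac d{dt}\frac F{\hat\lambda^2}\le-\frac c2\,\frac F{\hat\lambda^2}+C,
\]
and so $\sqrt D\le C(1+B)\lambda$ on $[0,t_1)$, with $C$ independent of $B_1$.  Choosing
$B_1=2C(1+B)$, and then $\delta_2$, we conclude that $t_1=T$.  Now \eqref{e:slow} gives
\[
\frac d{dt}(\log\zeta)^2=6+o(1).
\]
Thus $\zeta$, and with it $\lambda$, cannot tend to zero in finite time.  Proposition
\ref{p:trap}(b) shows that $T=\infty$ and $\lambda\rightarrow0$.  Integrating the last equation and
using $|\log\zeta|=(1+o(1))\Lambda$ completes the proof.
\end{proof}

\section{A pointwise estimate for the mean curvature.}

The bound $|H-2|\le C\sqrt{D\ell}$ degenerates on the neck as $\lambda\rightarrow0$, and it does not
prevent the two halves from crossing.  To improve it we apply \eqref{e:energy} with $\Phi$ taken from
the flux at an earlier time.  The neck may have changed size in the meantime, so we first cut it out.
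A logarithmic cutoff does this without loss.

\begin{lem}
\label{l:cutoff}
Consider a dumbbell in $\cN_\delta$, a number $\tau\in[\lambda^2/4,1/4]$, and a smooth function
$\Psi$ with $\Psi(0)=\Psi(X)=0$.  There is a smooth function $\Phi$, vanishing on $[0,\tau X]$ and at
$X$, such that
\[
\vn{\Phi}_0\le\vn{\Psi}_0,\qquad\vn{\Phi'}_1\le C\vn{\Psi'}_1,\qquad
\vn{\Psi-\Phi}_0^2\le C\tau\vn{\Psi'}_1^2.
\]
\end{lem}

\begin{proof}
We may assume $\vn{\Psi'}_1=1$.  Put $\xi=x/X$ and $l=|\log\tau|$.  Fix a smooth function
$\eta_0:\R\rightarrow[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$, and let
\[
\Phi=\eta\Psi,\qquad\eta=\eta_0(\log\xi/\log\tau).
\]
The first estimate is clear.  The derivatives of $\eta$ are supported where
$\tau\le\xi\le\sqrt\tau$.  On this set $u$ is comparable to $x$, and by Lemma \ref{l:hardy}
\[
x|\eta'|+x^2|\eta''|\le C/l,\qquad|\Psi|/x+|\Psi'|\le C\sqrt l.
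\]
Therefore $|\eta'\Psi|\le C$ and
\[
\int u\big(\eta''\Psi+2\eta'\Psi'\big)^2dx\le\frac Cl\int_\tau^{\sqrt\tau}\frac{d\xi}\xi\le C,
\]
which gives the second estimate.  For $\xi\le\sqrt\tau$ we have $u\le C\sqrt\tau$, as well as
$1-\eta\le Cl^{-1}\log(\sqrt\tau/\xi)$ and $\ell\le C\big(l+\log(\sqrt\tau/\xi)\big)$.  Hence
\[
\vn{\Psi-\Phi}_0^2\le C\int(1-\eta)u\ell\,dx
\le C\sqrt\tau\int_0^{\sqrt\tau}\log\frac{\sqrt\tau}\xi\,d\xi=C\tau.\qedhere
\]
\end{proof}

We impose a mild regularity condition on the initial flux: at $t=0$ there should be a smooth function
$\Psi_0$, vanishing at $0$ and $X$, with
\begin{equation}
\label{R}
\tag{R}
\vn{\Psi_0'}_1<1,\qquad\vn{J-\Psi_0}_0^2<\lambda.
\end{equation}

\begin{prop}
\label{p:holder}
There is an absolute constant $\gamma>0$ such that every balanced flow which starts in
$\cN_{\delta_1}$ and satisfies \eqref{R} obeys, for all $t<T$,
\begin{equation}
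\label{e:morrey}
\int_0^\tau\frac{J^2}u\,dx\le C\tau^\gamma\qquad\text{for }\lambda(t)^2\le\tau\le1.
\end{equation}
Consequently $|H-2|\le CD^{1/4}$ on $\{x\le3/2\}$.
\end{prop}

\begin{proof}
Fix $t<T$ and $\tau\in[\lambda(t)^2,1/4]$, and put $t_0=\max\{t-\tau,0\}$.  Since
$\int_0^T\dot\lambda^2dt\le1$, we have $\lambda\le2\sqrt\tau$ on $[t_0,t]$.  Apply Lemma
\ref{l:cutoff} at time $t_0$, with $\Psi=J(\cdot,t_0)$ if $\tau<t$ and with $\Psi=\Psi_0$ otherwise.
Extend the resulting $\Phi$ to $[t_0,t]$ as a fixed function of $\xi=x/X$.

On the support of $\Phi$ we have $\xi\ge\tau\ge\lambda^2/4$, so there $u$ is comparable to
$\xi(1-\xi)$ throughout $[t_0,t]$.  Thus $\vn{\Phi}_0$ and $\vn{\Phi'}_1$ change by at most an
absolute factor on this interval.  In particular $\vn{\Phi}_0\le C$.

We now integrate \eqref{e:energy} over $[t_0,t]$.  At the final time, $\Phi=0$ on $[0,\tau]$, and
$b(t)^2\le\lambda(t)\le\sqrt\tau$ by \eqref{B}.  At time $t_0$, the quantity $\vn{J-\Phi}_0^2$ is at
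most $C\tau N(t_0)$ if $\tau<t$, and at most $2\lambda(0)+C\tau\le C\sqrt\tau$ otherwise.  Setting
$N=0$ for negative times, we obtain in both cases
\[
\int_0^\tau\frac{J^2}u\,dx\Big|_t+c_0\int_{t-\tau}^tN\,dt'\le C\tau N(t-\tau)+C\sqrt\tau.
\]
In terms of the continuous, piecewise smooth function
\[
Y(\tau)=\sqrt\tau+\int_{t-\tau}^tN\,dt',
\]
this says that for some absolute $\gamma>0$ and all $\tau\ne t$ in our range,
\begin{equation}
\label{e:hole}
\int_0^\tau\frac{J^2}u\,dx\Big|_t+Y(\tau)\le\frac\tau\gamma\,\frac{dY}{d\tau}.
\end{equation}
Hence $\tau^{-\gamma}Y$ is nondecreasing.  As $Y(1/4)\le2$, we get $Y(\tau)\le C\tau^\gamma$.
Dividing \eqref{e:hole} by $\tau$ and integrating from $\tau$ to $2\tau$ now gives \eqref{e:morrey}
for $\tau\le1/8$.  For larger $\tau$ it is trivial.

Finally, divide $[0,1]$ at the points $2^k\lambda^2$, $k\ge0$.  The integral of $1/u$ over each piece
is bounded.  If $\tau_k$ are the right endpoints of the pieces, then
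\[
\int_0^1|H'|\,dx=\int_0^1\frac{|J|}u\,dx\le C\sum_k\min\big\{\sqrt D,\tau_k^{\gamma/2}\big\}
\le CD^{1/4}\sum_k\tau_k^{\gamma/4}\le CD^{1/4}.
\]
On $[1,3/2]$ we have $|H-2|\le C\sqrt D$ by \eqref{e:basic}, and the last assertion follows.
\end{proof}

\begin{rmk}
The passage from \eqref{e:hole} to a power decay is the hole-filling device of elliptic regularity
theory \cite{Wi}, applied here to time intervals.  It requires no monotonicity of $\lambda$ and no
knowledge of its rate of decay.
\end{rmk}

\section{Proof of the bubbling theorems.}

The proof has three steps.  We write down a path of initial surfaces, determine the lifespan of a
balanced flow selected from it, and then verify (i)--(iii).  In the first two steps $\beta>0$ is a
small parameter, and all error terms refer to $\beta\rightarrow0$, uniformly in $\sigma\in[-1,1]$.  We
set
\[
\alpha=\beta^{2/3}\ \text{ for Theorem \ref{t:finite}},\qquad
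\alpha=0\ \text{ for Theorem \ref{t:infinite}}.
\]

\emph{Step 1: the initial surfaces.}
Fix a smooth cutoff $\chi(r)$ equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac12$.  Fix a
nonnegative $\varphi\in C_c^\infty(\frac14,\frac12)$, normalised so that
\[
\vartheta(r)=\int_r^{1/2}\frac{\varphi(\varrho)\,d\varrho}{\varrho(1-\varrho^2)^{3/2}}
\]
has $\vartheta(0)=1$.  Regard $W$ as a function of the radius $\varrho$ on the catenoid.  It decays
and is not identically zero, so $\varrho W/\sqrt{\varrho^2-1}$ is not constant.  We may therefore
choose $q\in C_c^\infty(1,\infty)$ with
\begin{equation}
\label{e:q}
\int_1^\infty q_\varrho\,\frac{\varrho W}{\sqrt{\varrho^2-1}}\,d\varrho=1.
\end{equation}
For $\beta\le r\le1$ define
\[
w(r)=r^2+\beta(1-\beta)\chi(r)-\alpha\varphi(r)+\sigma\beta^3q(r/\beta).
\]
For $r\le\frac14$ we have the factorisation
\begin{equation}
\label{e:factor}
r^2-w^2=(r^2-\beta^2)\big((1-\beta)^2-r^2\big)\big(1+O(\beta^2)\big),
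\end{equation}
and we see that $0<w<r$ on $(\beta,1)$.

Consider the meridian which starts at $(\beta,0)$ and has $rz_s=w$, that is,
$dz/dr=w/\sqrt{r^2-w^2}$.  Its mean curvature is $w_r/r$.  It generates a piece of an unduloid near
$r=\beta$, and a piece of a unit sphere for $r\ge\frac12$.  Adding the upper hemisphere and
reflecting, we obtain a smooth embedded dumbbell which depends continuously on $\sigma$.

As $\beta\rightarrow0$ its upper half converges smoothly to a unit sphere away from the origin, and
its magnification by $1/\beta$ converges to the catenoid.  In between, $u'=2-O(u+\beta^2/u)$.  It
follows that $X\rightarrow2$ and that $u/\omega-U(y)/(2+2y)\rightarrow0$ uniformly.

The function $H-2$ is the sum of two terms.  The first is supported in $\frac14\le r\le\frac12$ and
is $O(\alpha+\beta)$ with all its derivatives.  The second is $\sigma\beta q_\varrho/\varrho$,
evaluated at $\varrho=r/\beta$.  If $\Psi_0$ is the flux of the first term, then
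\[
\vn{\Psi_0'}_1\le C(\alpha+\beta),\qquad\vn{J-\Psi_0}_0\le C\beta,\qquad
\sqrt D\le C(\alpha+\beta).
\]
Since $dy=\varrho^2(\varrho^2-1)^{-1/2}d\varrho$ on the catenoid, \eqref{e:q} gives
\[
b=\int(H-2)\Delta\psi_\beta\,dx=\beta\big(\sigma+o(1)\big).
\]

Next we compute the trace-free curvature, using $|A^o|^2=2P^2/u^2$, $P=w-\frac12rw_r$ and
$dx=r^2(r^2-w^2)^{-1/2}dr$.  On the part of the meridian before $r$ reaches $\frac14$ we have
$P=\beta(1-\beta)+O(\beta^3)$.  On the rest $P/u=O(\alpha+\beta)$.  By \eqref{e:factor},
\begin{align*}
\frac1{8\pi}\int_M|A^o|^2d\mu
&=(1-\beta)\int_\beta^{1/4}\frac{\beta^2\big(1+O(r^2)\big)}{r^2\sqrt{r^2-\beta^2}}\,dr
+O(\alpha^2+\beta^2)\\
&=1-\beta+O\big(\alpha^2+\beta^2|\log\beta|\big)<1.
\end{align*}

Let $f_0^\sigma$ be the dilation of this dumbbell whose upper half encloses volume $4\pi/3$.  The
dilation factor is $1+o(1)$.  For small $\beta$ we thus have a path in $\cN_{\delta_1}$ which
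satisfies \eqref{R} and $\int_M|A^o|^2d\mu<8\pi$.  Since $\sqrt{\lambda D}=O(\beta^{7/6})$,
Proposition \ref{p:select} applies.  Let $f$ be the balanced flow that it provides.

\emph{Step 2: the lifespan.}
If $\alpha=0$, then $\sqrt{D(0)}\le C\lambda(0)$.  For small $\beta$, Proposition \ref{p:immortal}
gives $T=\infty$ and $\Lambda(t)^2/t\rightarrow6$.

Now let $\alpha=\beta^{2/3}$.  Translate the undilated upper half so that its spherical part is
centred at $(0,0,1)$.  For $\beta\le r\le\frac12$ its underside is then the graph
\[
z=1-\sqrt{1-r^2}+\alpha\vartheta(r)+O\big(\alpha^2+\beta|\log\beta|\big),
\]
where $0\le\vartheta\le1$ and the error is $o(\alpha)$.  The plane of the waist is at height
$\alpha+o(\alpha)$.  Up to a set of volume $o(\alpha)$, the enclosed body is the unit ball with a
layer of volume at most $\pi\alpha/4$ removed, which is a fraction of at most $3\alpha/16$.  Hence its
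barycentre is at height at most $1+3\alpha/16+o(\alpha)$, and the dilation factor is at most
$1+\alpha/16+o(\alpha)$.  It follows that
\[
\zeta(0)\le\Big(1-\frac{13\alpha}{16}\Big)\Big(1+\frac\alpha{16}\Big)-1+o(\alpha)
=-\frac34\alpha+o(\alpha).
\]
Since $D(0)=O(\alpha^2)$, Proposition \ref{p:trap} gives $T<\infty$ and $\lambda(t)=o(\sqrt{T-t})$.

\emph{Step 3: properties {\rm(i)--(iii)}.}
By Proposition \ref{p:trap}(a), $\sup_{[0,T)}D$ is as small as we wish when $\beta$ is small.
Proposition \ref{p:holder} controls $H$ for $x\le3/2$, and we must extend this to the pole.

By \eqref{e:height}, a ball of radius $\rho\le1/4$ about a point with $x\ge3/2$ meets only the part
$\{x\ge1/2\}$ of the upper half.  This part is initially spherical, and on it $\int|A|^4d\mu\le C$ at
all times.  By \eqref{e:simon}, Theorem \ref{t:local} applies with an absolute radius $\rho$.  Using
its second estimate for small times and its first afterwards, we get $|\nabla H|\le C$ on
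$\{x\ge3/2\}$.  Where $u\ge\sqrt D$, estimate \eqref{e:basic} gives $|H-2|\le CD^{1/4}$, and the
remaining polar cap has diameter at most $CD^{1/4}$.  Hence
\[
|H-2|\le CD^{1/4}\qquad\text{on }S^2\times[0,T).
\]
By \eqref{e:P} we now have
\[
z'=\frac H2+\frac Pu\ge1-CD^{1/4}>0,
\]
so every $f(\cdot,t)$ is an embedding.  The Gauss--Bonnet theorem gives
\[
\int_M|A|^2d\mu=\int_MH^2d\mu-8\pi=24\pi+O(D^{1/4}).
\]
This proves (i).

We know that $\lambda\rightarrow0$ as $t\rightarrow T$.  By \eqref{e:structure}, \eqref{e:neck} and
\eqref{e:P2}, the rescaled curvatures $\lambda k_2$ and $-\lambda k_1$ converge to $1/U$, locally
uniformly in $y$.  Points with $y\rightarrow\infty$ leave every compact set after rescaling, by
\eqref{N} and \eqref{e:height}.  So $\lambda^{-1}M_t$ converges locally in $C^2$ to the catenoid.  On
the lobes $|A|\le C$, by \eqref{e:P} and the bound on $H$.  With \eqref{e:neck} this gives
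$\lambda\max|A|\rightarrow\sqrt2$.

On $[t-\lambda(t)^4,t]$ the waist radius changes by at most $\lamb@$, where
$\lamb@=\lambda(t)^2$, because $\int_0^T\dot\lambda^2dt\le1$.  Thus $|A|\le C/\lambda(t)$ on this
interval.  Theorem \ref{t:local}, with $\rho$ a small multiple of $\lambda(t)$, bounds all derivatives
of the rescaled curvature.  This proves (ii), and with Step 2 also the rates in both theorems.

The neck $\{x\le\lambda\}$ shrinks to the origin, since $u\le C\lambda$ and $z\le C\lambda\Lambda$
there.  By \eqref{e:neck}, the total curvature of the neck and its reflection satisfies
\[
4\pi\int_0^\lambda|A|^2dx\longrightarrow4\pi\int_0^\infty\frac2{U^2}\,dy=8\pi.
\]
As $|A|\le C$ on the lobes, Theorem \ref{t:local} bounds all derivatives of curvature on compact
subsets of $\R^3\setminus\{0\}$.  If $T<\infty$, the speed and its derivatives are therefore bounded
there, and $M_t$ converges smoothly.  If $T=\infty$, then $D\rightarrow0$, and \eqref{e:height} and
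\eqref{e:lobe} identify the limit as the two unit spheres; the convergence is again smooth away from
the origin.

In either case \eqref{e:P} shows that both principal curvatures of the limit are close to one.  Its
meridian reaches the origin horizontally, because $z_s=rk_2$.  Each half is thus a convex $C^{1,1}$
sphere, tangent at the origin to the plane $z=0$.  Finally, by \eqref{e:simon} the lobes contribute at
most $C\rho^2$ to the integral of $|A|^2$ over any ball of radius $\rho$.  This gives the convergence
of measures in (iii), and completes the proof of Theorems \ref{t:finite} and \ref{t:infinite}.
\qed

\section{Concluding remarks.}

Apart from symmetry and the normalisation of volume, the proof needs only open conditions on the path
$f_0^\sigma$.  Every sufficiently close path of dumbbells with the same volume therefore also
contains an initial surface with the conclusions of Theorem \ref{t:finite}, or of Theorem
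\ref{t:infinite}.  In this sense both kinds of bubbling have codimension at most one among dumbbells.
We have not shown that the balanced parameter is unique, and we have not followed unbalanced flows
after they leave $\cN_\delta$.  It is natural to expect that on one side the neck opens, and that on
the other it pinches conically as in \cite{Wpinch}.  Our examples do not rule out a version of
Wheeler's conjecture for generic data.

The amount $8\pi$ is the least that can concentrate while $H$ stays bounded.  Indeed, rescale such a
flow at points where $|A|$ attains its maximum over all earlier times.  By Theorem \ref{t:local} a
subsequence converges to a complete oriented minimal surface which is not flat, and such a surface has
$\int|A|^2d\mu\ge8\pi$ by Osserman's theorem \cite{Os}.  We do not know whether Theorem
\ref{t:lifespan} holds for every $\epsilon_0<8\pi$ without a hypothesis on $H$.  The exact rate of
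collapse in Theorem \ref{t:finite} also remains open.

\end{document}
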